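\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\IZ}{\mathbb Z}\newcommand{\IQ}{\mathbb Q}\newcommand{\IP}{\mathbb P}
\newcommand{\bL}{\mathbf L}\newcommand{\bU}{\mathbf U}\newcommand{\tL}{\widetilde{\mathbf L}}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\fq}{\mathfrak q}\newcommand{\fp}{\mathfrak p}\newcommand{\so}{\mathfrak{so}}
\newcommand{\OG}{\mathrm{OG6}}\newcommand{\Db}{\mathrm D^b}\newcommand{\HH}{\mathrm H}
\newcommand{\SH}{\mathrm{SH}}\newcommand{\OO}{\mathrm O}\newcommand{\id}{\mathrm{id}}
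\DeclareMathOperator{\NS}{NS}\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\td}{td}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}

\title{A derived Torelli theorem for O'Grady's sixfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two projective manifolds of type $\OG$ are derived equivalent if and only if their extended Mukai lattices are Hodge isometric. Moreover, an orientation preserving Hodge isometry comes from a derived equivalence exactly when it respects the class of a point modulo twice the dual lattice.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an irreducible holomorphic symplectic manifold deformation equivalent to O'Grady's sixfold \cite{OG}. Its Beauville--Bogomolov--Fujiki lattice is $\bL = 3\bU \oplus 2[-2]$, as computed by Rapagnetta \cite{Rap}. The \emph{extended Mukai lattice} of $X$ is
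\[
 \tL(X) = \IZ\alpha \oplus \HH^2(X,\IZ) \oplus \IZ\beta \;\cong\; \tL = 4\bU \oplus 2[-2],
\]
where $\alpha,\beta$ are isotropic classes of type $(1,1)$, orthogonal to $\HH^2(X,\IZ)$, with $(\alpha,\beta)=-1$.

Grossi, Onorati and Veniani \cite{GOV} determined the isometries of $\bL$ that come from symplectic birational transformations of finite order. Here we determine the isometries of $\tL$ that come from equivalences of derived categories, and we deduce when two manifolds of type $\OG$ are derived equivalent.

By Taelman \cite{Tae}, an equivalence $\Db(X) \to \Db(Y)$ \emph{induces} a rational Hodge isometry $\tL(X)_\IQ \to \tL(Y)_\IQ$. We begin with two constraints on it.

\begin{theorem}[\S\ref{proof:A}]\label{thm:A}
Let $X,Y$ be projective manifolds of type $\OG$. If $\varphi$ is induced by an equivalence $\Db(X)\to\Db(Y)$, then $\varphi(\tL(X)) = \tL(Y)$ and
\begin{equation}\label{eq:level}
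 \varphi(\beta) \equiv \beta \mod 2\tL(Y)^\vee .
\end{equation}
\end{theorem}

There is no such congruence for K3 surfaces. For instance, the reflection in $\alpha+\beta$ is induced by a spherical twist on every K3 surface, but it is never induced in type $\OG$. Up to orientation (see \S\ref{sub:mukai}), the congruence is the only obstruction.

\begin{theorem}[\S\ref{proof:B}]\label{thm:B}
Let $X,Y$ be projective manifolds of type $\OG$. Every orientation preserving Hodge isometry $\varphi\colon\tL(X)\to\tL(Y)$ satisfying \eqref{eq:level} is induced by an equivalence $\Db(X)\to\Db(Y)$.
\end{theorem}

These two theorems describe the image of $\Aut(\Db(X))$ in $\OO(\tL(X))$ up to index at most $2$. In particular, on a projective manifold all the isometries classified in \cite{GOV} are induced by autoequivalences, although no nontrivial one comes from a symplectic automorphism. Our main result follows, without any assumption on the Picard number.

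\begin{theorem}[Derived Torelli theorem, \S\ref{proof:C}]\label{thm:C}
Two projective manifolds $X,Y$ of type $\OG$ satisfy $\Db(X)\simeq\Db(Y)$ if and only if $\tL(X)$ and $\tL(Y)$ are Hodge isometric.
\end{theorem}

\begin{corollary}[\S\ref{proof:C}]\label{cor:count}
Suppose that $\NS(X)$ is generated by a class of square $2d>2$ and divisibility $1$, and that $d$ has $k$ distinct prime factors. Then exactly $2^{k-1}$ manifolds of type $\OG$ are derived equivalent to $X$, and no two of them are birational.
\end{corollary}

The proof of Theorem~\ref{thm:B} uses the group $\Aut_0(X)\cong(\IZ/2\IZ)^8$ of automorphisms acting trivially on $\HH^2$, which by \cite{GOV} contains every symplectic automorphism of finite order. The dual of a Lagrangian fibration of type $\OG$ is its quotient by a subgroup $K\cong(\IZ/2\IZ)^4$ of this group \cite{Kim}. Condition \eqref{eq:level} allows us to find a manifold with two transverse fibrations having the same group $K$. Composing their Poincar\'e sheaves gives a reflexive sheaf on the product. We show that this sheaf is projectively hyperholomorphic. Its singular locus and its jumping loci are then trianalytic, and this forces it to be a vector bundle and the kernel of an equivalence. Twistor deformations carry it to $X\times Y$.

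We do not decide whether an equivalence can reverse the orientation, nor whether every Fourier--Mukai partner of $X$ is of type $\OG$.

\subsection{Historical note}
The derived Torelli theorem for K3 surfaces is due to Mukai and Orlov \cite{Orl}; for the analogue of Theorem~\ref{thm:B} see \cite{HLOY}. In type $\mathrm{K3}^{[n]}$, Beckmann \cite{Bec} found a lattice preserved by equivalences, and Markman \cite{Mar} deformed Fourier--Mukai kernels along twistor lines. Kapustka and Kapustka \cite{KK} showed that the deformed kernels remain equivalences. Maulik, Shen, Yin and Zhang \cite{MSYZ} deduced that birational manifolds of this type are derived equivalent; we borrow their way of crossing a wall with two kernels. For Kummer type, see \cite{DWZ,Yan}.

The idea of composing the Poincar\'e sheaves of two transverse fibrations is from \cite{KK}. Hartlieb and Shah \cite{HS} developed it for types $\mathrm{K3}^{[n]}$ and $\mathrm{OG10}$, using stability arguments of Bottini \cite{Bot}, and theirs is the work closest to ours. It starts from Arinkin's duality for compactified Jacobians \cite{Ari} and its analogue for intermediate Jacobians, and deduces hyperholomorphicity from it. These dualities do not cover type $\OG$, so we argue in the opposite direction and obtain the duality as a consequence (Proposition~\ref{prop:equiv}).

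\subsection{Contents of the paper}
Section~\ref{sec:prelim} collects what we need on lattices, cohomology and hyperholomorphic sheaves. Section~\ref{sec:proofs} contains the construction of the kernel and the proofs of the theorems.

\section{Preliminaries}\label{sec:prelim}

We fix our conventions on lattices in \S\ref{sub:lattices}, on cohomology in \S\ref{sub:coh}, and on derived equivalences in \S\ref{sub:mukai}. The Torelli theorem is stated in \S\ref{sub:torelli}. In \S\ref{sub:hyper} we put known results on hyperholomorphic sheaves into the form used later. Throughout, $X$, $Y$ and $Z$ are manifolds of type $\OG$.

\subsection{Lattices}\label{sub:lattices}
We write $(x,y)$ for the bilinear form and $q(x)=(x,x)$; powers of cohomology classes are cup products. Let $N$ be $\bL$ or $\tL$. The nonzero elements of $N^\sharp=N^\vee/N$ have squares $-\frac12,-\frac12,-1$ modulo $2\IZ$. Hence a vector $x\in N^\vee$ with $q(x)\in2\IZ$ lies in $N$, and primitive isotropic vectors have divisibility $1$.

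A \emph{wall class} is a vector $\delta\in N$ with $q(\delta)=-2$, or with $q(\delta)=-4$ and $\delta\in2N^\vee$. The reflection $\rho_\delta$ in a wall class is integral.

\begin{lemma}\label{lem:split}
If $L_1,L_2\in\tL$ are primitive and isotropic, there is a decomposition $\tL=\bU\oplus\bL$ with $L_1,L_2\in\bL$.
\end{lemma}
\begin{proof}
By Eichler's criterion \cite[Proposition~3.3]{GHS}, the orbit of a primitive vector $v$ in $\bL$ or $\tL$ is determined by $q(v)$ and by the class of $v/\mathrm{div}(v)$ in the discriminant group. So we can move $L_1$ into the first copy of $\bU$, and then move the component of $L_2$ in $3\bU\oplus2[-2]$ into $\bU\oplus2[-2]$.
\end{proof}

\subsection{Cohomology}\label{sub:coh}
Let $\SH(X)\subset\HH^*(X,\IQ)$ be the subring generated by $\HH^2$, and let $\fq\in\Sym^2\HH^2$ be the dual of the bilinear form. All Chern classes of $X$ lie in $\SH(X)$, and $c_2(X)=2\fq$ \cite[\S4]{BS}. For $x\in\HH^2$ we have \cite{Rap,Rio}
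\begin{equation}\label{eq:numbers}
 \int x^6=60\,q(x)^3,\qquad \int\fq x^4=144\,q(x)^2,\qquad \int e^x\td_X=\tfrac23(s^3-s),
\end{equation}
where $s=2+q(x)/2$. The Lie algebra $\so(\HH^2)$ acts on $\HH^*(X,\IQ)$ by derivations, and by \cite{GKLR} we have, as representations,
\begin{equation}\label{eq:H4}
 \HH^4(X,\IQ)\cong\Sym^2\HH^2\oplus{\textstyle\bigwedge^2}\HH^2\oplus\IQ^{135}.
\end{equation}

For a complex $\cE$ of nonzero rank we put $\mu(\cE)=c_1(\cE)/\rk\cE$ and define classes $\kappa_j(\cE)\in\HH^{2j}$ by
\[
 \ch(\cE)=\rk(\cE)\,e^{\mu(\cE)}(1+\kappa_2+\kappa_3+\cdots).
\]
On $X\times Y$ we denote by $\kappa_{1,1}$ the component of $\kappa_2$ in $\HH^2(X)\otimes\HH^2(Y)$, regarded as a bilinear form on $\HH^2(X)\times\HH^2(Y)$.

\subsection{Derived equivalences}\label{sub:mukai}
The following facts are taken from \cite{Tae} and \cite[\S\S2--4]{Bec}. There is a natural graded surjection $\Pi\colon\Sym^3\tL(X)_\IQ\to\SH(X)$ with
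\begin{equation}\label{eq:Pi}
 \Pi(\alpha^3)=6,\qquad\Pi(\alpha^2\lambda)=2\lambda,\qquad\Pi(\beta^2\lambda)=4\lambda^\vee,\qquad\Pi(\beta^3)=4[\mathrm{pt}].
\end{equation}
Here $\lambda\in\HH^2$, and $\lambda^\vee\in\HH^{10}$ is defined by $\int\lambda^\vee x=(\lambda,x)$. The Mukai pairing $\langle\,,\rangle$ pulls back to an $\OO(\tL_\IQ)$-invariant form. Multiplication by $e^\lambda$ corresponds to the isometry
\[
 B_\lambda(a\alpha+x+s\beta)=a\alpha+(x+a\lambda)+\bigl(s+(x,\lambda)+\tfrac a2q(\lambda)\bigr)\beta .
\]
The Mukai vector of a topological line bundle of class $\lambda$ is $\Pi(v_\lambda^3)/6$, where $v_\lambda=B_\lambda(\alpha+\beta)$. An equivalence acts on cohomology preserving the Mukai pairing and the Mukai vectors of topological $K$-theory. It acts on $\SH$ through $\Sym^3\varphi$ for a unique rational Hodge isometry $\varphi$, which is the isometry it induces. The shift induces $-\id$.

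We orient the maximal positive subspaces of $\HH^2(X,\mathbb R)$ by the real and imaginary parts of the symplectic form $\sigma$ and a K\"ahler class. For $\tL(X)$ we append $\alpha-\beta$.

\subsection{Torelli theorem}\label{sub:torelli}
Mongardi and Rapagnetta \cite{MR} proved that every orientation preserving isometry $\HH^2(X,\IZ)\to\HH^2(Y,\IZ)$ is a parallel transport operator. They also proved that the K\"ahler cone $\cK_X$ is one of the chambers cut out in the positive cone by the wall classes of $\NS(X)$, and that prime divisors of negative square are proportional to wall classes. By the Torelli theorem \cite[Theorem~1.3]{MarS}, a Hodge isometry sending a K\"ahler class to a K\"ahler class comes from an isomorphism.

Let $W_X$ be the group generated by the reflections in the wall classes of $\NS(X)$. It is transitive on the chambers and is generated by the reflections in the faces of $\cK_X$. In particular, the Hodge lattice $\HH^2(X,\IZ)$ determines $X$ (see also \cite{Lin}). We let $W_X$ act on $\tL(X)$ fixing $\alpha$ and $\beta$.

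\subsection{Hyperholomorphic sheaves}\label{sub:hyper}
A closed subset of a hyperk\"ahler manifold is \emph{trianalytic} if it is analytic for every complex structure of the twistor sphere. Its singular locus is trianalytic, and its tangent spaces at smooth points are quaternionic \cite{Ver2}.

\begin{lemma}\label{lem:tri}
A trianalytic subset of $X$ containing a germ of a Lagrangian submanifold equals $X$. A trianalytic subset contained in a fibre of a Lagrangian fibration is finite.
\end{lemma}
\begin{proof}
After passing to iterated singular loci, the germ meets the smooth locus, and a quaternionic subspace containing a Lagrangian subspace is the whole tangent space. In the second case, $\sigma$ is both zero and nondegenerate on the smooth locus.
\end{proof}

Let $\psi\colon\HH^2(X,\IQ)\to\HH^2(Y,\IQ)$ be a Hodge isometry, and let $\omega$ and $\psi\omega$ be K\"ahler classes. The pairs $(\omega,\psi\omega)$ and $(\sigma,\psi\sigma)$ define a hyperk\"ahler structure on $X\times Y$. We call a class on $X\times Y$ \emph{$\psi$-invariant} if it is killed by $\so(\HH^2(X))$, acting diagonally through $\psi$. Such a class is $\mathrm{SU}(2)$-invariant. The next statement is Verbitsky's \cite{Ver1,Ver2}, applied to the trace-free part of the curvature.

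\begin{proposition}\label{prop:reflexive}
Let $\cF$ be a reflexive sheaf on $X\times Y$, slope polystable for $(\omega,\psi\omega)$, with $\psi$-invariant $\kappa_2$. Then the trace-free curvature of its Hermite--Einstein metric is $\mathrm{SU}(2)$-invariant, and the set $\Sigma$ where $\cF$ is not locally free is trianalytic.
\end{proposition}
\begin{proof}
By \cite[Theorem~3]{BaS}, the metric exists outside $\Sigma$ and has square integrable curvature. The trace-free part $F$ is a primitive $(1,1)$-form. Write $F=F_0+F_+$, with $F_0$ invariant and $F_+$ orthogonal to the invariant forms. For the complex structure $J$, the form $F_0$ is primitive of type $(1,1)$ and $F_+$ is of type $(2,0)+(0,2)$. By the pointwise Hodge--Riemann relations, $\operatorname{tr}(F\wedge F)\wedge(\omega_I^{10}-\omega_J^{10})$ is a nonzero constant multiple of $|F_+|^2\mathrm{vol}$. The current $\operatorname{tr}(F\wedge F)$ represents a multiple of $\kappa_2$ \cite[\S3]{SW}. So the integral vanishes, and $F_+=0$.

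Thus $\mathcal End\,\cF$ is holomorphic and Hermite--Einstein outside $\Sigma$ for every complex structure of the sphere. By \cite[Theorem~2]{BaS}, it extends in each of them to a reflexive sheaf, and the connection extends smoothly wherever this sheaf is locally free. Hence all these extensions have the same singular set. This set is $\Sigma$, since a reflexive module over a regular local ring is free if its endomorphism module is \cite[Theorem~4.4]{AG}.
\end{proof}

Call a K\"ahler class \emph{generic} if it is orthogonal to no nonzero class of $\NS$. The following is due to Markman \cite[\S5]{Mar} and to Kapustka and Kapustka \cite[Theorem~2.3]{KK}; see also \cite[\S2.2]{HS}.

\begin{proposition}\label{prop:deform}
Let $X_0,Y_0,X,Y$ be projective of type $\OG$, and let $\psi\colon\HH^2(X_0,\IQ)\to\HH^2(Y_0,\IQ)$ be a Hodge isometry. Assume the following.
\begin{enumerate}[\rm(i)]
\item $\cE_0$ is a vector bundle on $X_0\times Y_0$ defining an equivalence, with $\psi$-invariant $\kappa_2$, and slope stable for a K\"ahler class $(\omega,\psi\omega)$ with $\omega$ generic.
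\item $g_1\colon\HH^2(X_0,\IZ)\to\HH^2(X,\IZ)$ and $g_2\colon\HH^2(Y_0,\IZ)\to\HH^2(Y,\IZ)$ are parallel transport operators, and $g_2\psi g_1^{-1}$ is a Hodge isometry sending some K\"ahler class to a K\"ahler class.
\item $c$ is a $(1,1)$-class with $c\equiv(g_1\oplus g_2)\mu(\cE_0)$ modulo $\HH^2(X\times Y,\IZ)$.
\end{enumerate}
Then there is a vector bundle $\cE$ on $X\times Y$ defining an equivalence, with $\rk\cE=\rk\cE_0$, $\mu(\cE)=c$ and $\kappa_{1,1}(\cE)=(g_1\otimes g_2)\kappa_{1,1}(\cE_0)$.
\end{proposition}
\begin{proof}
We recall the argument. Choose the K\"ahler class of $X$ in (ii) generic. Join the twistor line of $(X_0,\omega)$ to that of $X$, marked by $g_1^{-1}$, by a chain of twistor lines meeting at manifolds with trivial Picard group. At these nodes the K\"ahler cone is the positive cone, so $\psi$ carries the chain to a chain starting from $Y_0$. By the Torelli theorem at the last node, this chain ends at $Y$, marked by $g_2^{-1}$.

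Proposition~\ref{prop:reflexive} deforms $\IP(\cE_0)$ along the first line. At a node all slopes vanish, so the endomorphism bundle is polystable for every K\"ahler class. Its Hermite--Einstein connection is hyperholomorphic and preserves the multiplication, so the projective bundle deforms along the next line. At the end, (iii) allows us to twist the underlying smooth bundle by a line bundle and to choose the trace of the curvature of type $(1,1)$. This gives $\cE$.

Along each line the bundles $\cE_x^\vee\otimes\cE_{x'}$ are hyperholomorphic, so the dimensions of their cohomology groups are constant \cite{Ver1}. Hence the criterion of Bondal and Orlov continues to hold.
\end{proof}

\section{Proofs}\label{sec:proofs}

Theorem~\ref{thm:A} is proved in \S\ref{proof:A}. We study a single fibration in \S\ref{sub:fib} and \S\ref{sub:poincare}, construct the kernel from two fibrations in \S\ref{sub:two}, and show that it defines an equivalence in \S\ref{sub:dual}. The other two theorems follow in \S\ref{proof:B} and \S\ref{proof:C}.

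\subsection{Proof of Theorem~\ref{thm:A}}\label{proof:A}
For vectors $u,u'\in\tL_\IQ$ of square $-2$ we have
\[
 \langle\Pi(u^3)/6,\Pi(u'^3)/6\rangle=\tfrac23(s^3-s),\qquad s=-(u,u').
\]
Indeed, the left side is a polynomial in $s$ by invariance, and \eqref{eq:numbers} gives its values on the pairs $v_\lambda,v_{\lambda'}$. For $u=\varphi(v_\lambda)$ and $u'=v_{\lambda'}$ with $\lambda,\lambda'$ integral, the left side is an integer. A rational number $s$ with $2s^3-2s\in\IZ$ is an integer. Since the $v_{\lambda'}$ span $\tL(Y)$, we get $u\in\tL(Y)^\vee$, and so $u\in\tL(Y)$ because $q(u)=-2$. Thus $\varphi$ is integral, and so is its inverse.

For isotropic $u,u'$, invariance and \eqref{eq:Pi} give $\langle\Pi(u^3)/4,\Pi(u'^3)/4\rangle=-\frac32(u,u')^3$. Put $u=\varphi(\beta)=a\alpha+\lambda+s\beta$. The class $\Pi(u^3)/4$ is the image of the point class. It is therefore the Mukai vector of a topological $K$-class, and so are its monodromy translates. Hence $(u,\beta)=-a$ is even, and so is $(u,\rho_\delta u)=(\lambda,\delta)^2$ for each $\delta\in\HH^2(Y,\IZ)$ of square $-2$. These $\delta$ span $\bL$, so $\lambda\in2\bL^\vee$. As $u$ has divisibility $1$, the integer $s$ is odd. This is \eqref{eq:level}. \qed

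\subsection{Lagrangian fibrations}\label{sub:fib}
A \emph{standard triple} $(X,L,R)$ consists of classes $L,R\in\NS(X)$ with
\[
 q(L)=0,\qquad(L,R)=1,\qquad q(R)=-2,
\]
such that $L$ is nef and is orthogonal to no wall class of $\NS(X)$. We put
\[
 \theta=R+L,\qquad h=R+2L,\qquad T=\langle L,R\rangle^\perp\cong L^\perp/\IZ L .
\]

The cone $\cK_X$ is the only chamber with $L$ in its closure. Let $\delta=aR+bL+w$ be a wall class of $\NS(X)$, with $w\in T$ and $a=(\delta,L)>0$. Then $2ab=q(\delta)+2a^2-q(w)\ge0$, so $(\delta,h)=b\ge0$. Hence $h$ is nef and $h+L$ is ample. By \S\ref{sub:torelli}, the triple is determined by the Hodge lattice $T$. The periods that occur form the complement of a locally finite union of hyperplanes in the period domain of $T$, whose two components are exchanged by $\OO(T)$. So all standard triples are deformation equivalent. By \cite[\S7]{MR} and \cite{Mat}, the system $|L|$ defines a Lagrangian fibration $\pi\colon X\to B=\IP^3$, which is flat.

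The group $\Aut_0(X)\cong(\IZ/2\IZ)^8$ is invariant under deformation \cite{HT,MW}. Given $\lambda\in\HH^2(X,\IZ)$, choose a unitary line bundle of class $\lambda$ with invariant curvature. Each element of $\Aut_0(X)$ lifts to it, uniquely up to a scalar. Commutators of lifts define the pairing $c_\lambda\colon\Aut_0(X)^2\to\{\pm1\}$ of the theta group (cf.\ \cite{OGtheta}). It is additive in $\lambda$ and compatible with parallel transport.

\begin{lemma}\label{lem:fib}
Let $(X,L,R)$ be a standard triple.
\begin{enumerate}[\rm(i)]
\item $\pi$ has a section $e$, whose image $S$ satisfies $x|_S=(x,R)L|_S$ for all $x\in\HH^2$.
\item The radical $K$ of $c_L$ has order $16$. It acts trivially on $B$, and on each smooth fibre by the translations in the kernel of the polarization $h$.
\item The fibres of $\pi$ are integral outside a subset of codimension $2$ in $B$.
\item $\sum_{k\in K}[kS]\in\SH(X)$.
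\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $(A,\Xi)$ be a principally polarized abelian surface of Picard number $1$. The sheaves $\cO_C$, for $C\in|2\Xi|$, are stable with Mukai vector $(0,2\Xi,-4)$. The resolved Albanese fibre containing them is of type $\OG$ \cite{PR}, and they form a section $S$ of its support map to $|2\Xi|$. Let $R\in\bL^\vee$ be the class of a line in $S$. From $2\fq|_S=c_2(T_S\oplus\Omega_S)=-4L^2$ we get $q(R)=-2$, so $R\in\bL$. The fibration and the section deform as long as $L$ and $R$ remain algebraic \cite{Mat,Voi}. So (i) is an open condition, and it holds for some standard triple.

It is also a closed condition. A limit cycle $S'$ of such sections satisfies $h\cdot[S']=0$ and $(h+L)^3\cdot[S']=1$. Hence $S'$ is integral, and the nef class $h$ is numerically trivial on it. So $S'\to B$ is finite of degree $1$, hence an isomorphism.

(ii) In the model above, $\Aut_0=A[2]\times\hat A[2]$ (see \cite{MW,Kim}). The second factor acts trivially on $|2\Xi|$, and the first acts through the Heisenberg representation. Hence $K=\hat A[2]$. The projective representation on $\HH^0(L)$ is constant under deformation, so $K$ always has order $16$ and fixes $B$. Being symplectic, $K$ acts on smooth fibres by translations. These preserve $h$, whose kernel has order $(h^3L^3/6)^2=16$.

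(iii) A prime divisor not dominating $B$ is orthogonal to $L$. It cannot have negative square, so its class is a multiple of $L$, and it is pulled back from $B$. Thus the fibre over the generic point of any prime divisor of $B$ is integral. It has a smooth rational point by (i), so it is geometrically integral.

(iv) If $k\in K$ fixes a point of $S$, it acts trivially on the tangent space there, so $k=1$. Hence the sixteen sections $kS$ are disjoint, and their sum has self-intersection $16\cdot(-4)$. By \eqref{eq:numbers} and $\int_Sx^3=(x,R)^3$, each of them has orthogonal projection $\bar S=R^3/24+R\fq/48$ to $\SH(X)$. We compute $\bar S^2=\int_S\bar S=-\frac14$. So $\gamma=\sum[kS]-16\bar S$ has $\gamma^2=0$. The class $\gamma$ is real of type $(3,3)$, and $h\gamma=0$. The Hodge--Riemann relations hold for $h$, since it is conjugate to a K\"ahler class under $\mathrm{SO}(\HH^{1,1}_{\mathbb R})$. Therefore $\gamma=0$.
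\end{proof}

\begin{lemma}\label{lem:sameK}
If $L_1,L_2\in\HH^2(X,\IZ)$ are isotropic and $L_1\equiv L_2\bmod2\bL^\vee$, then $c_{L_1}=c_{L_2}$.
\end{lemma}
\begin{proof}
The number $(L_1,L_2)$ is even, so $4$ divides $q(L_1-L_2)$. Only one nonzero class of $2\bL^\vee/2\bL$ has square divisible by $4$. On O'Grady's original sixfold it is represented by a prime divisor of square $-4$, the divisor of sheaves that are not locally free \cite{Rap}. The corresponding line bundle has a one-dimensional space of sections, so its commutator pairing is trivial. We conclude by parallel transport.
\end{proof}

\subsection{The Poincar\'e sheaf}\label{sub:poincare}
Let $B^0\subset B^1\subset B$ be the loci of smooth and of integral fibres. By \cite{AF}, the smooth locus $G$ of $\pi$ over $B^1$ is a commutative group scheme with unit $e$, and its addition extends to an action $m\colon G\times_BX\to X$. Moreover $G$ is $\delta$-regular: over a general point of a divisor of $B$, the fibre of $G$ has an abelian quotient of dimension at least $2$.

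The variety $X\times_BX$ is a normal local complete intersection, and the complement of $G\times_BX$ has codimension at least $2$. Let $\Theta$ be the line bundle of class $h$, which is trivial on $S$. We define $\cP$ as the reflexive extension of
\[
 m^*\Theta\otimes p_1^*\Theta^{-1}\otimes p_2^*\Theta^{-1}
\]
to $X\times_BX$. It is symmetric in the two factors, and it is invertible wherever $\pi$ is smooth at one of the two coordinates. Lifts of elements of $K$ to $\Theta$ act on $m^*\Theta\otimes p_2^*\Theta^{-1}$, and scalars act trivially. So $\cP$ is equivariant for the action of $K$ on the second factor. Over $B^0$ it descends to the Poincar\'e bundle of the abelian scheme $X$ and its dual $X/K$. We write $\ch(\cP)$ for its Chern character as a sheaf on $X\times X$.

For $\lambda\in T_\IQ$ consider the Eichler transvection
\[
 \tau_\lambda(x)=x+(x,L)\lambda-\bigl((x,\lambda)+\tfrac12q(\lambda)(x,L)\bigr)L .
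\]
It is the exponential of a nilpotent element of $\so(\HH^2)$, so it acts on the ring $\HH^*(X,\IQ)$.

\begin{lemma}\label{lem:equivariance}
There is a dense open $\OO(T)$-invariant set of periods of standard triples for which the following holds. The class $\ch(\cP)$ is invariant under the diagonal action of $\so(T)$, and for all $\lambda\in T_\IQ$
\begin{equation}\label{eq:equivariance}
 (\tau_\lambda\otimes1)\ch(\cP)=\ch(\cP)\,p_2^*e^\lambda,\qquad(1\otimes\tau_\lambda)\ch(\cP)=\ch(\cP)\,p_1^*e^\lambda .
\end{equation}
\end{lemma}
\begin{proof}
Take an algebraic family of standard triples with section, over a smooth irreducible base, with dominant period map. After shrinking the base, the sheaves $\cP$ form a flat family, so $\ch(\cP)$ is locally constant. The periods of this family contain a set as in the statement. The class $\ch(\cP)$ is a Hodge class on the very general member, which gives the first claim.

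Now consider a member on which a class $\lambda\in T$ is algebraic. After replacing $\lambda$ by a multiple, there is a rational section $s$ whose translation $t$ satisfies $t^*h=h+\lambda$ on the generic fibre. The birational map $t$ fixes $L$, so it preserves $\cK_X$ and is an automorphism. It preserves $\sigma$, and it acts trivially on $\mathrm{Pic}^0$ of the generic fibre. Hence $t^*$ is trivial on $L^\perp/\IZ L$, and $t^*=\tau_\lambda$ on $\HH^2$.

On the full cohomology, $t^*\tau_\lambda^{-1}$ commutes with $\tau_\lambda$ and preserves the Hodge--Riemann forms. It is thus the semisimple part of the integral operator $t^*$, and its eigenvalues have modulus $1$. So it has finite order. Taking a further multiple of $\lambda$, we get $t^*=\tau_\lambda$ in all degrees.

The line bundle $\cP_s=(s\times\id)^*\cP$ has class $\lambda$. The sheaves $(t\times\id)^*\cP$ and $\cP\otimes p_2^*\cP_s$ agree over $B^0$ by the theorem of the cube, and both are trivial along $(e,e)$. By Lemma~\ref{lem:fib}(iii), all vertical divisors of $X\times_BX$ come from $B$. So the two sheaves are isomorphic, which gives the first identity in \eqref{eq:equivariance} for $\lambda$.

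This identity is polynomial in $\lambda$ and stable under addition, so it defines a subspace of $T_\IQ$. The classes that become algebraic somewhere in the family span $T_\IQ$, so it always holds. The second identity follows by symmetry.
\end{proof}

We call such triples \emph{general}, and we use the section provided by the family.

\subsection{Two transverse fibrations}\label{sub:two}
Fix primitive isotropic vectors $L_1,L_2\in\bL$, and let $M$ be the saturation of their span. Until the end of \S\ref{sub:dual} we assume that
\begin{equation}\label{eq:pair}
 r=(L_1,L_2)>0,\qquad L_1\equiv L_2\bmod2\bL^\vee,\qquad M\text{ contains no wall class}.
\end{equation}

\begin{lemma}\label{lem:Z}
There is a marked manifold $Z$ with classes $R_1,R_2$ such that $(Z,L_1,R_1)$ and $(Z,L_2,R_2)$ are general standard triples and $L_1+L_2$ is ample.
\end{lemma}
\begin{proof}
We choose a period $\sigma$ in $M^\perp$, which has signature $(2,4)$. If $\delta$ is a wall class with $(\delta,L_1)(\delta,L_2)\le0$, its projection to $(M^\perp)^\vee$ is nonzero and has square at least $-4$. The hyperplanes orthogonal to such vectors are locally finite in the period domain. So there is a dense open set of periods for which no such $\delta$ is algebraic, and for which both Hodge lattices $L_i^\perp/\IZ L_i$ are as in Lemma~\ref{lem:equivariance}.

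Pick $\sigma_0$ in this set, and $u_i\in\bL$ with $(u_i,L_i)=1$. By adding long vectors of $M^\perp$, we can make the projections of $u_1,u_2$ to $M^\perp_{\mathbb R}$ approach two independent directions orthogonal to $\sigma_0$. Then some $\sigma$ close to $\sigma_0$ is orthogonal to $u_1$ and $u_2$. Put $R_i=u_i-(1+q(u_i)/2)L_i$.

By surjectivity of the period map, there is a marked $Z$ with period $\sigma$. Changing the marking by an element of $\pm W_Z$ makes $L_1+L_2$ ample. The $L_i$ are then nef and orthogonal to no wall class of $\NS(Z)$.
\end{proof}

We add an index $i$ to the objects attached to $(Z,L_i,R_i)$. By Lemma~\ref{lem:sameK}, the two fibrations have the same group $K$. The map $f=(\pi_1,\pi_2)\colon Z\to B_1\times B_2$ is finite and flat, of degree $D=L_1^3L_2^3=24r^3$. Its base change
\[
 F\colon V=Z\times_{B_1}Z\times_{B_2}Z\longrightarrow Z\times Z,\qquad(x,z,y)\longmapsto(x,y),
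\]
is finite and flat too. The variety $V$ is normal, being a local complete intersection which is smooth in codimension $1$. Let $\cN$ be the reflexive hull of $\cP_1(x,z)\otimes\cP_2(y,z)$. The group $K$ acts on it through the middle factor. Define reflexive sheaves
\[
 \cF=F_*\cN,\qquad\cE=\cF^K,\qquad\rk\cE=D/16=\tfrac32r^3 .
\]
Where $\cP_1$ and $\cP_2$ are Cohen--Macaulay, they are flat over the middle factor and their tensor product is Cohen--Macaulay. So $\cF$ agrees with the convolution of the kernels $\cP_1$ and $\cP_2$ outside codimension $3$, and the two have the same $\ch_j$ for $j\le2$.

Let $\iota\colon T_{1,\IQ}\to T_{2,\IQ}$ be the isometry obtained by identifying each $T_{i,\IQ}$ with $M^\perp_\IQ$ by orthogonal projection. Define a rational Hodge isometry $\psi$ of $\HH^2(Z,\IQ)$ by
\[
 \psi(L_1)=L_2,\qquad\psi(R_1)=R_2,\qquad\psi|_{T_1}=-\iota .
\]
Finally, define $b_i\in T_{i,\IQ}$ by $L_2=r\tau_{b_1}\theta_1$ and $L_1=r\tau_{b_2}\theta_2$.

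\begin{lemma}\label{lem:chern}
We have $\mu(\cF)=(-b_1-2L_1,\,-b_2-2L_2)$ and $\kappa_{1,1}(\cF)(x,y)=-(\psi x,y)/3r$. The class $\kappa_2(\cF)$ is $\psi$-invariant.
\end{lemma}
\begin{proof}
\emph{The components on one factor.} By symmetry it suffices to treat the first factor, and we drop the index $1$. Let $A$ be a general fibre of $\pi_2$, and put
\[
 \cG=Rp_{1*}(\cP\otimes^Lp_2^*\cO_A),\qquad\Phi(\gamma)=p_{1*}\bigl(\ch(\cP)\,p_2^*\gamma\bigr).
\]
The components in question are those of $\ch(\cG)=\Phi(L_2^3)$, and \eqref{eq:equivariance} gives $\ch(\cG)=r^3e^{-b}\Phi(\theta^3)$. Since $\lambda\theta^3=0$ for $\lambda\in T$, Lemma~\ref{lem:equivariance} shows that $\Phi(\theta^3)$ is invariant under $\so(T)$ and under all $\tau_\lambda$. That is, it is invariant under the stabilizer $\fp\subset\so(\HH^2)$ of $L$. So every $\kappa_j(\cG)$ is $\fp$-invariant. As $\bigwedge^2\HH^2$ has no $\fp$-invariants, \eqref{eq:H4} gives
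\[
 \mu(\cG)=-b+cL,\qquad\kappa_2(\cG)=a\fq+a'L^2+z,
\]
with $z\in\IQ^{135}$, which is orthogonal to $\SH(Z)$. We determine $c$, $a$ and $a'$ by two computations.

First, the restriction of $\cG$ to a section $kS$ is the direct image of a torsion line bundle under $A\to\IP^3$. Its Chern character is $D\td_{\IP^3}^{-1}=De^{-2L}(1+L^2/6)$. Averaging over $K$ removes the contribution of $z$, by Lemma~\ref{lem:fib}(iv). Hence
\begin{equation}\label{eq:test1}
 c=-2,\qquad-2a+a'=\tfrac16 .
\end{equation}

Second, let $\ell\subset B$ be a general line. The curve $C=A\cap\pi^{-1}(\ell)$ lies in $G$, and
\[
 L\cdot C=D,\qquad\chi(\cO_C)=-D,\qquad h\cdot C=D\,(h,L_2)/r=D\bigl(1-\tfrac12q(b)\bigr).
\]
On $G$ we have $Rp_{2*}(\cP\otimes p_1^*\Theta)=\pi^*R\pi_*\Theta\otimes\Theta^{-1}$. Since $\chi(h+tL)=4\binom{t+4}3$ by \eqref{eq:numbers}, the complex $R\pi_*\Theta$ has the Chern character of $\cO(1)^{\oplus4}$. Therefore
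\[
 \chi(\pi^{-1}(\ell),\cG\otimes\Theta)=4\bigl(\chi(\cO_C)+L\cdot C-h\cdot C\bigr)=D\bigl(2q(b)-4\bigr).
\]
By Riemann--Roch, the same number equals
\[
 D\int e^yL^2(1+\kappa_2+\cdots)\td_Z,\qquad y=\theta-2L-b,
\]
where $(y,L)=1$ and $q(y)=q(b)-4$. If $\gamma$ is $\fp$-invariant, then $\int\gamma x^k$ is a polynomial in $(x,L)$ and $q(x)$, so $\int\gamma L^2y=\int\gamma L^2=0$. Only two terms remain in the integral, and \eqref{eq:numbers} gives
\[
 \tfrac1{24}\int y^4L^2+\tfrac12\bigl(a+\tfrac16\bigr)\int\fq y^2L^2=2q(y)+48\bigl(a+\tfrac16\bigr)=2q(b)+48a .
\]
Thus $a=-\frac1{12}$, and $a'=0$ by \eqref{eq:test1}. So $\kappa_2(\cG)=z-\fq/12$ is $\so(\HH^2)$-invariant.

\emph{The mixed component.} Let $\lambda_i\in T_{i,\IQ}$. Apply $\tau_{\lambda_1}\otimes\tau_{\lambda_2}$ to the Chern character of the convolution and restrict to $S_1\times S_2$. By \eqref{eq:equivariance}, the result is $f_*(e^{\lambda_1+\lambda_2}\td_Z)\td_{B_1\times B_2}^{-1}$. Write
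\[
 f_*(e^{\lambda_1+\lambda_2}\td_Z)=De^{x_0L_1+y_0L_2}(1+\xi L_1L_2+\cdots),
\]
so that $\xi=\kappa_{1,1}(\tau_{-\lambda_1}R_1,\tau_{-\lambda_2}R_2)$. By \eqref{eq:numbers}, the integral of this class against $e^{(x-x_0)L_1+(y-y_0)L_2}$ is $\frac23(s^3-s)$, with
\[
 s=rxy+2+\tfrac12q(\iota\lambda_1+\lambda_2).
\]
(There are no linear terms in $s$, because the integral has no terms $x^3y^2$ or $x^2y^3$.) The coefficient of $x^2y^2$ is $D\xi/4$, and so
\[
 3r\xi=2+\tfrac12q(\iota\lambda_1+\lambda_2)=-(\tau_{\iota\lambda_1}R_2,\tau_{-\lambda_2}R_2)=-(\psi\tau_{-\lambda_1}R_1,\tau_{-\lambda_2}R_2).
\]
The vectors $\tau_\lambda R_i$ span $\HH^2(Z,\IQ)$. This proves the formula for $\kappa_{1,1}$, which is visibly $\psi$-invariant.
\end{proof}

\begin{lemma}\label{lem:stable}
We have $\mu(\cE)=\mu(\cF)$. There is a generic K\"ahler class $\omega$ such that $\psi\omega$ is K\"ahler and, with respect to $(\omega,\psi\omega)$, the sheaf $\cE$ is stable and $\cF$ is polystable.
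\end{lemma}
\begin{proof}
Decompose $\cF=\bigoplus\cE_\chi$ according to the characters of $K$. The action of $K$ on $V$ is free in codimension $1$. So the $\cE_\chi$ are direct images of rank one sheaves on $V/K$ which differ by torsion divisor classes. Hence they all have the same $\mu$.

On the geometric generic fibre of $Z\times Z\to B_1\times B_2$, the sheaf $\cE_\chi$ is a sum of pairwise nonisomorphic, numerically trivial line bundles, indexed by the $K$-orbits in the fibre of $f$. The Galois group permutes them transitively, as $Z$ is irreducible. Hence a saturated subsheaf $0\ne\cG\ne\cE_\chi$ has negative degree on this fibre with respect to $(h_1,h_2)$. Writing $(\xi_1,\xi_2)=\mu(\cG)-\mu(\cE_\chi)$, this means that
\[
 (\xi_1,L_1)+(\xi_2,L_2)\le-1/D .
\]
For a K\"ahler class $(\omega,\psi\omega)$, the difference of slopes is a positive multiple of $(\xi_1,\omega)+(\xi_2,\psi\omega)$, by the Fujiki relation. Take a very general real $(1,1)$-class $\omega'$ near $h_1+L_1$. Then $\omega'$ and $\psi\omega'$ are K\"ahler, so $(\xi_1,\omega')+(\xi_2,\psi\omega')$ is bounded above independently of $\cG$. The class $\omega=L_1+\varepsilon\omega'$ works for small rational $\varepsilon>0$.
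\end{proof}

\subsection{Local freeness and duality}\label{sub:dual}
We give $Z\times Z$ the hyperk\"ahler structure of Lemma~\ref{lem:stable}, so that Proposition~\ref{prop:reflexive} applies to $\cF$.

\begin{proposition}\label{prop:CM}
The sheaves $\cP_1$ and $\cP_2$ are Cohen--Macaulay, and $\cF$ is locally free.
\end{proposition}
\begin{proof}
Let $\Sigma$ be the singular set of $\cF$. It is trianalytic, and it is the image of the set where $\cN$ is not Cohen--Macaulay. The slices $\Sigma_x=\{y:(x,y)\in\Sigma\}$ are trianalytic, and so is the proper subset $\Sigma'=\{x:\Sigma_x=Z\}$.

Let $N\subset Z\times_{B_1}Z$ be the set where $\cP_1$ is not Cohen--Macaulay. If $\pi_2$ is smooth at $y$, then near $(x,z,y)$ the sheaf $\cN$ is the pullback of $\cP_1$ by a smooth map. For such $y$ we therefore have
\begin{equation}\label{eq:sing}
 y\in\Sigma_x\iff\pi_2(y)\in\pi_2(N_x).
\end{equation}
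Every fibre of $\pi_2$ has smooth points, because there is a section.

Suppose that $N_x\ne\emptyset$. By \eqref{eq:sing}, $\Sigma_x$ contains a Lagrangian germ, so $x\in\Sigma'$ by Lemma~\ref{lem:tri}. This shows that $p_1(N)\subset\Sigma'$. Using \eqref{eq:sing} again, we get $\pi_2(N_x)=B_2$. So $N_x$ has dimension $3$ and contains a component of a fibre of $\pi_1$. Since $\cP_1$ is symmetric, this component lies in $p_1(N)$, hence in $\Sigma'$. Lemma~\ref{lem:tri} now gives $\Sigma'=Z$, a contradiction.

Hence $\cP_1$ is Cohen--Macaulay, and the same argument applies to $\cP_2$. It follows that $\cN$ is Cohen--Macaulay, so $\cF$ is locally free.
\end{proof}

In particular, $\cE$ is a vector bundle with $\mathrm{SU}(2)$-invariant trace-free curvature. Lemma~\ref{lem:stable} holds for an open set of classes $\omega$, apart from genericity, and the corresponding algebras $\mathfrak{su}(2)$ generate $\so(\HH^2)$. So $\kappa_2(\cE)$ is $\psi$-invariant. Translating the first variable of $\cP_1$ by $k\in K$ changes its linearization by the character $c_h(k,\cdot)$. This is the Weil pairing on $K$, which is nondegenerate. So the summands $\cE_\chi$ are the bundles $(k\times\id)^*\cE$, and $\kappa_{1,1}(\cE)=\kappa_{1,1}(\cF)$.

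\begin{proposition}\label{prop:equiv}
Each $\cP_i$ defines an equivalence $\Phi_i\colon\Db(Z)\to\Db([Z/K])$, and $\cE$ defines an autoequivalence of $\Db(Z)$.
\end{proposition}
\begin{proof}
By symmetry, we only treat $\Phi_1$. By Proposition~\ref{prop:CM}, $P_x=\Phi_1(\cO_x)$ is a Cohen--Macaulay equivariant sheaf, supported on the fibre of $\pi_1$ through $x$. Let $\Phi_2^t\colon\Db([Z/K])\to\Db(Z)$ be the functor with kernel $\cP_2$ in the opposite direction. Then $\cE$ is the kernel of $\Phi_2^t\Phi_1$, and $\cE_x=\Phi_2^t(P_x)$.

Over $B_2^0$, the functor $\Phi_2^t$ is Mukai's equivalence for abelian schemes. Every associated component of $P_x$ dominates $B_2$. Restricting to $B_2^0$, we obtain two facts:
\begin{enumerate}[(a)]
\item the map $\Hom_K(P_x,P_{x'})\to\Hom(\cE_x,\cE_{x'})$ is injective;
\item $\Hom(\cE_x,\cE_{x'})=0$ unless $\pi_1(x)=\pi_1(x')$.
\end{enumerate}

Let $\Gamma=\{(x,x'):\Hom(\cE_x,\cE_{x'})\ne0\}$. The trace of the curvature of $\cE$ is harmonic, so it is a sum of forms pulled back from the two factors. Hence, for fixed $x$, the bundles $\cE_x^\vee\otimes\cE_{x'}$ form a hyperholomorphic family, up to a local twist by a line bundle on the parameter space. In every complex structure, their holomorphic sections are exactly the parallel ones. So $\Gamma$ is symmetric, and by semicontinuity its slice $\Gamma_x$ is trianalytic. By (b) and Lemma~\ref{lem:tri}, every $\Gamma_x$ is finite.

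Let $\cQ\in\Db(Z\times Z)$ be the kernel of $\Phi_1$ followed by its left adjoint. Its derived fibres are dual to the groups $\Ext^j_K(P_x,P_{x'})$, with $0\le j\le6$. It is supported on $Z\times_{B_1}Z$, and it equals $\cO_\Delta$ over $B_1^0$. We claim that its support lies in $\Gamma$.

Outside $\Gamma$, the groups with $j=0$ and $j=6$ vanish, by (a) and Serre duality. If the derived fibres of a complex lie in $s+1$ consecutive degrees, every component of its support has codimension at most $s$ \cite[\S5]{BM}. So a component not contained in $\Gamma$ has dimension at least $8$. By Lemma~\ref{lem:fib}(iii), it then contains $Z_b\times Z_b$ for the general point $b$ of a divisor in $B_1$.

The group $G_b$ has infinitely many torsion points. Choose one outside $K$, and extend it to a torsion section $t$ over an \'etale neighbourhood of $b$. The corresponding line bundle $\cP_t$ is torsion, and it is nontrivial on the general fibre. So the sheaves $R^j\pi_{1*}\cP_t$ vanish generically. They are torsion free by Koll\'ar's theorem \cite{Kol}, hence zero. It follows that $\Ext^*(P_{e(b)},P_{t(b)})=0$, a contradiction. This proves the claim.

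The support of $\cQ$ thus has codimension at least $6$. By the acyclicity lemma \cite[\S5]{BM}, $\cQ$ is a Cohen--Macaulay sheaf of pure dimension $6$. Its support is finite over $Z$, so every component dominates $Z$ and is the diagonal. Therefore $\cQ$ is a line bundle on $\Delta$. The counit $\cQ\to\cO_\Delta$ vanishes nowhere, since $P_x\ne0$ for all $x$. So $\Phi_1$ is fully faithful.

Both Serre functors are the shift $[6]$, and $\Db([Z/K])$ is indecomposable. Hence $\Phi_1$ is an equivalence \cite[Theorem~2.4 and Lemma~4.2]{BKR}. Finally, $\Phi_2^t$ is an equivalence because $\Phi_2$ is, and so is $\Phi_2^t\Phi_1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}\label{proof:B}
Call $\varphi$ \emph{admissible} if it satisfies the hypotheses of the theorem. Call an admissible $\varphi$ \emph{good} if $(\beta,\varphi^{-1}\beta)\ne0$ and the saturation of $\langle\beta,\varphi^{-1}\beta\rangle$ contains no wall class.

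Let $\varphi$ be good. Since $-\id$ is induced, we may normalize its sign so that $r=-(\beta,\varphi^{-1}\beta)>0$. Then there is a unique factorization
\begin{equation}\label{eq:factor}
 \varphi=B_{c_Y}\varphi_0B_{c_X},\qquad\varphi_0(\beta)=r\alpha,\quad\varphi_0(\alpha)=\beta/r,\quad\varphi_0|_{\HH^2}=-\psi_\varphi .
\end{equation}
Here $c_X,c_Y$ are rational $(1,1)$-classes, and $\psi_\varphi$ is a rational Hodge isometry. It preserves the orientation because $\varphi$ does.

\begin{proposition}\label{prop:good}
If $\varphi$ is good and $\psi_\varphi(\cK_X)\cap\cK_Y\ne\emptyset$, then $\varphi$ is induced by an equivalence whose kernel is a vector bundle of rank $\frac32r^3$.
\end{proposition}
\begin{proof}
Identify $\tL(X)$ with $\tL(Y)$ by $\varphi$, and put $L_1=\beta_X$ and $L_2=-\beta_Y$. By Lemma~\ref{lem:split}, we can write this lattice as $\bU\oplus\bL$ with $L_1,L_2\in\bL$. Then \eqref{eq:pair} holds. Let $Z$, $\psi$, $b_i$ and $\cE_0=\cE$ be as in \S\ref{sub:two}.

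Taking the quotient $L_i^\perp/\IZ L_i$ in $\bU\oplus\bL$ identifies $\HH^2(X,\IZ)$ with $\bU\oplus T_1$ and $\HH^2(Y,\IZ)$ with $\bU\oplus T_2$. Under these identifications, $\psi_\varphi=-(\id\oplus\iota)$. Moreover,
\begin{align*}
 -\alpha_X+c_X&\equiv L_2/r\equiv\theta_1+b_1\mod\IQ L_1,\\
 \alpha_Y+c_Y&\equiv L_1/r\equiv\theta_2+b_2\mod\IQ L_2 .
\end{align*}
So $c_X\equiv b_1$ and $c_Y\equiv b_2$ modulo integral classes.

We define isometries $g_i\colon\HH^2(Z,\IZ)=\langle L_i,R_i\rangle\oplus T_i\to\bU\oplus T_i$ as follows. On $T_i$, let $g_i$ be $-\id$. On $\langle L_1,R_1\rangle$, choose $g_1$ so that it preserves the orientation. On $\langle L_2,R_2\rangle$, put $g_2=-g_1\psi^{-1}$. Then $g_2\psi g_1^{-1}=\psi_\varphi$. So $g_2$ preserves the orientation too, and both are parallel transport operators. By Lemmas~\ref{lem:chern} and~\ref{lem:stable}, $(g_1\oplus g_2)\mu(\cE_0)\equiv(c_X,c_Y)$.

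Proposition~\ref{prop:deform} now gives an equivalence $\Db(X)\to\Db(Y)$. Its kernel is a bundle of rank $\frac32r^3$, with $\mu=(c_X,c_Y)$ and $\kappa_{1,1}(x,y)=-(\psi_\varphi x,y)/3r$. Write the induced isometry as $B_{c_Y}\varphi'B_{c_X}$. Then $\varphi'$ corresponds to the class $\frac32r^3(1+\kappa_2+\cdots)\sqrt{\td}$.

This correspondence and its inverse send the point class to a class of rank $\frac32r^3$ with no term in $\HH^2$. By \eqref{eq:Pi}, $\varphi'(\beta)=r\alpha$ and $\varphi'(\alpha)=\beta/r$. The image of $4\lambda^\vee=\Pi(\beta^2\lambda)$ is $\Pi(r^2\alpha^2\varphi'(\lambda))=2r^2\varphi'(\lambda)$. Computed from $\kappa_{1,1}$, it is $-2r^2\psi_\varphi(\lambda)$. Hence $\varphi'=\varphi_0$.
\end{proof}

For an ample class $H$ on $X$ and $k\in\IZ$, define an admissible isometry $t_k$ of $\tL(X)$ by
\[
 t_k(a\alpha+\lambda+s\beta)=\bigl(a+2k(\lambda,H)+2sk^2q(H)\bigr)\alpha+(\lambda+2skH)+s\beta .
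\]
It satisfies $t_k^{-1}=t_{-k}$. For $k\ne0$, the factorization \eqref{eq:factor} of $t_k$ gives $\psi_{t_k}=-\rho_H$.

\begin{lemma}\label{lem:good}
If $\varphi$ is admissible, then $\varphi t_{-k}$ is good for $|k|\gg0$.
\end{lemma}
\begin{proof}
Write $u=t_k\varphi^{-1}\beta=a_k\alpha+\lambda_k+s\beta$. The integer $s$ is odd and independent of $k$, and $sa_k\to+\infty$. Suppose that $\delta$ is a wall class in the saturation of $\langle\beta,u\rangle$. Then $\rho_\delta$ exchanges the two isotropic lines of this lattice, so
\[
 \varepsilon u=\beta+d\delta,\qquad\varepsilon=\pm1,\qquad d=-2(\beta,\delta)/q(\delta)\in\IZ .
\]
Pairing with $\beta$ gives $-\varepsilon a_k\in\{d^2,2d^2\}$. The coefficient of $\beta$ shows that $d$ divides $\varepsilon s-1$. For large $|k|$ this forces $\varepsilon s=1$. But then $\varepsilon a_k>0$, a contradiction.
\end{proof}

We next show that every element of $W_X$ is induced. It suffices to treat the reflection $\rho_\delta$ in a face of $\cK_X$. The function $H\mapsto\rho_H(\delta)$ is continuous and nonconstant on the ample cone, and its values have constant square. So we can choose an ample $H$ for which $\rho_H(\delta)$ is not proportional to a wall class.

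For a general point $x$ of the face, $-\rho_H(x)$ then lies in a chamber $w(\cK_X)$, with $w\in W_X$. For $k\gg0$, the isometries $\varphi=t_kw$ and $\rho_\delta\varphi$ are good by Lemma~\ref{lem:good}. The open set $\psi_\varphi(\cK_X)=-\rho_Hw(\cK_X)$ contains $x$, so it meets both $\cK_X$ and $\rho_\delta(\cK_X)$. By Proposition~\ref{prop:good}, both $\varphi$ and $\rho_\delta\varphi$ are induced, and hence so is $\rho_\delta$.

Now let $\varphi\colon\tL(X)\to\tL(Y)$ be good. Proposition~\ref{prop:good} applies to $w\varphi$ for some $w\in W_Y$, so $\varphi$ is induced. Finally, by Lemma~\ref{lem:good}, any admissible $\varphi$ is a product $(\varphi t_{-k})\,t_k$ of two good isometries. \qed

\subsection{Proof of Theorem~\ref{thm:C}}\label{proof:C}
One implication is Theorem~\ref{thm:A}. Conversely, let $\varphi\colon\tL(X)\to\tL(Y)$ be a Hodge isometry, and write $u=\varphi(\beta)=a\alpha+\lambda+s\beta$. We may compose $\varphi$ with $B_x$ for $x\in\NS(Y)$, and with the exchange of $\alpha$ and $\beta$.

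The Hodge class $\varphi(\alpha)$ has product $-1$ with $u$. So if $a$ and $s$ are both even, then $(\lambda,x)$ is odd for some $x\in\NS(Y)$, and $B_x$ makes $s$ odd. After an exchange if necessary, we may therefore assume that $a$ is odd. Applying $B_\lambda$ moves the middle component into $2\NS(Y)$. Then $s$ is even, because $u$ is isotropic. A last exchange gives $u\equiv\beta\bmod2\tL(Y)$.

If necessary, we also compose with the isometry which is $-\id$ on $\HH^2(Y,\IZ)$ and fixes $\alpha$ and $\beta$. Then $\varphi$ preserves the orientation, and Theorem~\ref{thm:B} applies. \qed

\begin{proof}[Proof of Corollary~\ref{cor:count}]
Let $N=\bU\oplus[2d]$ be the algebraic part of $\tL(X)$. By Theorem~\ref{thm:C}, \S\ref{sub:torelli} and surjectivity of the period map, the partners of type $\OG$ correspond to the embeddings $\bU\hookrightarrow N$ modulo Hodge isometries of $\tL(X)$. Different partners have nonisometric Hodge lattices $\HH^2$, so they are not birational.

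The transcendental lattice has rank $7$, so its only Hodge isometries are $\pm\id$. Since the divisibility is $1$, the gluing subgroup of $N\subset\tL(X)$ is all of $N^\sharp$. Thus the isometries of $N$ that extend to Hodge isometries are those acting as $\pm\id$ on $N^\sharp$. The group $\OO(N)$ is transitive on the embeddings, with stabilizer $\OO([2d])$, and it surjects onto $\OO(N^\sharp)$ \cite[Theorem~1.14.2]{Nik}. The number of orbits is therefore $|\OO(N^\sharp)/\{\pm\id\}|=2^{k-1}$.
\end{proof}

\end{document}
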